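\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Dense long paths and pebbling\\ in sparse acyclic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Let $f(m,n)$ be the least number of edges in an acyclic digraph that contains a directed path of length $n$ after the deletion of any $m$ vertices. In 1975, Erd\H os, Graham, and Szemer\'edi showed that the order of $f(n,n)$ is between $n\log n/\log\log n$ and $n\log n$. We prove that their lower bound is tight, and we determine $f(m,n)$ up to a constant factor for all $m$ and $n$. Our construction also shows that Valiant's depth reduction lemma cannot be improved, and that the largest cumulative pebbling cost of an $n$-vertex graph of bounded in-degree is $\Theta(n^2\log\log n/\log n)$.
\end{abstract}

\section{Introduction}

If a computation is described by an acyclic digraph, one may try to speed it up by storing a few intermediate results. Two notions measure how well a graph resists such attempts: \emph{depth-robustness} and \emph{pebbling cost}.

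All graphs in this note are directed and acyclic, and all paths are directed. The \emph{length} of a path is its number of edges. The \emph{depth} of a graph is the largest number of vertices on a path. We write $\log$ for the binary logarithm and $\ln$ for the natural one.

A graph has \emph{property $P(m,n)$} if for every set of at most $m$ vertices, there is a path of length $n$ avoiding this set. Let $f(m,n)$ denote the least number of edges in a graph with this property. The problem of estimating $f(m,n)$ was raised by Stoss, in connection with the complexity of Boolean functions. Erd\H os, Graham, and Szemer\'edi~\cite{EGS75} studied the case $m=n$ and proved that
$$c_1\frac{n\log n}{\log\log n}<f(n,n)<c_2\,n\log n$$
for suitable constants $c_1,c_2>0$. As far as we know, this gap has not been narrowed since. The main purpose of this note is to close it.

\begin{theorem}\label{thm:egs}
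Let $m$ and $n$ be positive integers, and let $L=\log(m+n)$. Then
$$f(m,n)=\Theta\left(n+\frac{mL}{\log(2+mL/n)}\right).$$
In particular, $f(n,n)=\Theta(n\log n/\log\log n)$.
\end{theorem}

A \emph{(parallel) pebbling} of a graph $G$ is a sequence of vertex sets $P_0=\emptyset,P_1,\dots,P_T$ such that every sink belongs to some $P_i$, and all in-neighbors of the vertices in $P_i\setminus P_{i-1}$ belong to $P_{i-1}$. Its \emph{cost} is $\sum_i|P_i|$. The \emph{cumulative pebbling cost} of $G$ is the least cost of a pebbling. Alwen and Serbinenko~\cite{AS15} introduced this parameter to measure the strength of memory-hard functions, which are used in password hashing.

Alwen and Blocki~\cite{AB16} showed that every $n$-vertex graph of bounded in-degree can be pebbled at cost $O(n^2\log\log n/\log n)$. Alwen, Blocki, and Pietrzak~\cite{ABP17} constructed graphs that require $\Omega(n^2/\log n)$. Later, Blocki \emph{et al.}~\cite{BHK19} matched the upper bound, assuming a conjecture on the depth-robustness of a certain random graph. We match it unconditionally.

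\begin{theorem}\label{thm:pebble}
For every sufficiently large $n$, there is a graph with $n$ vertices and maximum in-degree $2$ whose cumulative pebbling cost is $\Omega(n^2\log\log n/\log n)$.
\end{theorem}

Both results follow from the next theorem. Its first part is the depth reduction lemma of Valiant~\cite{V77}, which has its roots in~\cite{EGS75}. The second part is new.

\begin{theorem}\label{thm:depth}
(i) \cite{V77} Let $1\le r\le q$ be integers. From any graph with $M$ edges and depth at most $2^q$, one can delete at most $rM/q$ edges so that the depth becomes at most $2^{q-r}$.

(ii) There is a constant $C\ge2$ with the following property. For every $n$, there is a graph with $n$ vertices and in-degrees at most $2$ such that, after the deletion of any $k\le n/C$ vertices, its depth is at least $\frac1C\,n^{1-Ck/n}$.
\end{theorem}

Deleting the tail of an edge destroys every path through that edge. Hence, disjoint copies of the graph in (ii), with $n=2^q$, show that the bound $rM/q$ in (i) is tight up to a constant factor whenever $r\ge2\log C$.

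The two ends of the range of $k$ were understood before. For $k\le cn/\log n$, with a small constant $c$, linear depth was achieved in~\cite{ABP17}, building on~\cite{EGS75}. Schnitger~\cite{S83} showed that for every fixed $\varepsilon>0$, depth $n^{1-\varepsilon}$ can survive $\Omega_\varepsilon(n)$ deletions. The range needed for Theorems~\ref{thm:egs} and~\ref{thm:pebble} is $k=\Theta(n\log\log n/\log n)$. Here the best result known to us is due to Blocki and Cinkoske~\cite{BC21}, who used another construction of Schnitger~\cite{S82} to obtain depth $n/(\log n)^{1+\log\log n}$. For $k=cn\log\log n/\log n$, Theorem~\ref{thm:depth} gives depth at least $n/(C(\log n)^{Cc})$.

Our approach resembles an idea that Pach and Tomon~\cite{PT19} used to remove a factor of $\log\log n$ from Bollob\'as's bound~\cite{B77} on the chromatic number of Hasse diagrams of large girth. They divide an ordered vertex set into intervals, and join every two intervals with a strength that depends on their distance. The strengths are tuned so that a certain sum across any cut stays bounded, no matter how many intervals there are, and this one estimate controls all color classes.

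In our problem, the color classes are the levels of the graph that remains after the deletion. We give weight about $1/(v-u)$ to a pair $u<v$, and we bound the \emph{signed} weight across any cut, independently of the number of distance scales involved (Lemma~\ref{lemma:cut}). In place of random bipartite graphs, we use superconcentrators. The use of connecting gadgets to replace vertices of large degree is borrowed from~\cite{BC21}, and the use of long paths for the same purpose from~\cite{ABP17}.

\section{Sparse graphs of robustly large depth}

In this section, we establish Theorem~\ref{thm:depth}. We recall the short proof of part (i) for completeness.

\bigskip

\textit{Proof of Theorem \ref{thm:depth}, part (i).} Label each vertex with the length of the longest path ending there, written with $q$ binary digits. Labels increase along edges. Sort the edges into $q$ classes, according to the most significant digit in which the labels of their endpoints differ. Delete the $r$ smallest classes, and erase the corresponding $r$ digits from every label. The new labels increase along the remaining edges, and they take at most $2^{q-r}$ values.\hfill$\Box$

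\bigskip

Part (ii) requires three lemmas. Put $\phi(x)=x\ln x$, with $\phi(0)=0$. For distinct integers $u$ and $v$, let
$$\kappa(u,v)=\int_u^{u+1}\!\!\int_v^{v+1}\frac{dy\,dx}{y-x}.$$
Then $\kappa(v,u)=-\kappa(u,v)$. Moreover,
\begin{equation}\label{eq:kappa}
0<\kappa(u,v)\le\frac{2}{v-u}\qquad\mbox{for }u<v,
\end{equation}
because $\kappa(u,u+1)=2\ln2$, and $\kappa(u,v)\le1/(v-u-1)$ if $v-u\ge2$.

The first lemma rests on a classical identity for the Hilbert transform of a set, due to Stein and Weiss~\cite{SW59} and going back to Boole~\cite{B57}. We include its derivation.

\begin{lemma}\label{lemma:cut}
If $A$ and $B$ are disjoint sets of integers with $|A|=a$ and $|B|=b$, then
$$\sum_{u\in A}\sum_{v\in B}\kappa(u,v)\le\phi(a+b)-\phi(a)-\phi(b).$$
Equality holds if $A=\{1,\dots,a\}$ and $B=\{a+1\}$.
\end{lemma}

\begin{proof}
We may assume that $a,b\ge1$. Let $A^*=\bigcup_{u\in A}[u,u+1]$, and define $B^*$ similarly. Let $[p_1,q_1],\dots,[p_s,q_s]$ be the components of $A^*$, from left to right. For $y\notin A^*$, set
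$$F(y)=\int_{A^*}\frac{dx}{y-x}=\ln\prod_{i=1}^s\frac{y-p_i}{y-q_i}.$$
The sum in the lemma is equal to $\int_{B^*}F$.

The function $F$ is negative on $(-\infty,p_1)$. It decreases strictly from $+\infty$ to $-\infty$ on each interval $(q_i,p_{i+1})$, and from $+\infty$ to $0$ on $(q_s,\infty)$. Hence, for every $z>0$, the set $\{F>z\}$ is the union of $s$ disjoint intervals $(q_i,y_i)$, where $y_1,\dots,y_s$ are the roots of the polynomial
$$e^z\prod_{i=1}^s(y-q_i)-\prod_{i=1}^s(y-p_i).$$
By Vieta's formula, $\sum y_i=(e^z\sum q_i-\sum p_i)/(e^z-1)$. Thus, the measure of $\{F>z\}$ is $\sum(y_i-q_i)=a/(e^z-1)$. Since $B^*$ has measure $b$, we obtain
$$\int_{B^*}F\le\int_0^\infty\min\left\{b,\frac{a}{e^z-1}\right\}dz=\int_0^b\ln\left(1+\frac ax\right)dx=\phi(a+b)-\phi(a)-\phi(b).$$
For the last statement, note that in that case $F(a+1+x)=\ln(1+a/x)$ for $0<x\le1$.\hfill$\Box$
\end{proof}

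Given a function $g:\{1,\dots,N\}\to\mathbb Z$, call a pair $u<v$ \emph{bad} if $g(u)\ge g(v)$. Let $c(u)$ denote the number of elements $v$ with $g(v)=g(u)$, including $u$ itself.

\begin{lemma}\label{lemma:bad}
For every such function $g$, we have
$$\sum_{u<v\ \mathrm{bad}}\frac1{v-u}\ge\frac14\sum_{u=1}^N\ln c(u).$$
\end{lemma}

\begin{proof}
Let $W^-$ be the sum of $\kappa(u,v)$ over the bad pairs $u<v$, and let $W^+$ be the sum over the other pairs $u<v$. Adding up the cases of equality in Lemma~\ref{lemma:cut} for $a=1,\dots,N-1$, we get $W^++W^-=\phi(N)$.

Let $V_1,\dots,V_p$ be the level sets of $g$, in increasing order of the value of $g$. Apply Lemma~\ref{lemma:cut} with $A=V_1\cup\dots\cup V_{i-1}$ and $B=V_i$, and sum over $i$. The right-hand sides telescope, so
$$W^+-W^-\le\sum_{(u,v):\,g(u)<g(v)}\kappa(u,v)\le\phi(N)-\sum_{i=1}^p\phi(|V_i|).$$
Here the first inequality follows from the antisymmetry of $\kappa$. Consequently, $2W^-\ge\sum_i\phi(|V_i|)=\sum_u\ln c(u)$, and we are done by (\ref{eq:kappa}).\hfill$\Box$
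\end{proof}

A \emph{superconcentrator of order $s$} is a graph with $s$ designated sources, called \emph{inputs}, and $s$ other designated vertices that are sinks, called \emph{outputs}. It is required that for every $j\le s$, any $j$ inputs are linked to any $j$ outputs by $j$ vertex-disjoint paths. Valiant~\cite{V76} proved that for every $s$ there is a superconcentrator of order $s$ with $O(s)$ edges; see also~\cite{P77}. Replace the edges entering each vertex by a binary tree directed towards that vertex. In this way, we may assume that all our superconcentrators have $O(s)$ vertices and in-degrees at most $2$.

\begin{lemma}\label{lemma:sc}
Let $G$ be a graph and $S\subset V(G)$. For $v\notin S$, let $h(v)$ be the largest number of vertices on a path of $G-S$ ending at $v$. Let $H\subset G$ be a superconcentrator containing at most $r$ vertices of $S$. Suppose that $X$ is a set of inputs and $Y$ is a set of outputs of $H$, both disjoint from $S$, and that $h(x)\ge h(y)$ for all $x\in X$ and $y\in Y$. Then $\min\{|X|,|Y|\}\le r$.
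\end{lemma}

\begin{proof}
Otherwise, $H$ contains $r+1$ disjoint paths from $X$ to $Y$. One of them avoids $S$, and $h$ increases strictly along it, a contradiction.\hfill$\Box$
\end{proof}

\textit{Proof of Theorem \ref{thm:depth}, part (ii).} Let $t$ be a positive integer and $N=2^t$. We construct a graph $G$ with the following two properties, where $C_0\ge1$ is an absolute constant.
\begin{enumerate}
\item $G$ has between $tN$ and $C_0tN$ vertices, and its in-degrees are at most $2$.
\item For every proper subset $S\subset V(G)$, the depth of $G-S$ is at least $tNe^{-36|S|/N}$.
\end{enumerate}
This implies the theorem with $C=210C_0$. Indeed, for $n<2C_0$ the statement is trivial. Otherwise, choose the largest $t$ with $C_0t2^t\le n$, and add isolated vertices to $G$ until it has $n$ vertices. We have $tN\ge n/(4C_0)$ and $t\le\log n$, so that $1/N\le4C_0(\log n)/n$. A set of $k\le n/C$ vertices cannot cover $V(G)$. After its deletion, the depth is at least
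$$\frac{n}{4C_0}\exp\left(-\frac{144C_0k\log n}{n}\right)\ge\frac1C\,n^{1-Ck/n}.$$

We build $G$ from two kinds of pieces. A \emph{hub} consists of two superconcentrators of order $2t$ and $2t$ disjoint paths, called \emph{lanes}. The $i$th lane has length $\lceil2t/i^2\rceil$, and it runs from the $i$th output of the first superconcentrator to the $i$th input of the second. The inputs of the first superconcentrator are the \emph{entrances} of the hub, and the outputs of the second are its \emph{exits}. As $\sum1/i^2<2$, a hub has $O(t)$ vertices. Take $N$ disjoint hubs, numbered $1,\dots,N$.

For each $s\in\{1,2,4,\dots,N/2\}$, divide $\{1,\dots,N\}$ into consecutive intervals $I_1,\dots,I_{N/s}$ of size $s$. Whenever $j-i\in\{1,2\}$, add a superconcentrator of order $s$, called the \emph{bridge} from $I_i$ to $I_j$. Its inputs are identified with one exit of each hub in $I_i$, and its outputs with one entrance of each hub in $I_j$. Its other vertices are new. A hub needs at most $2t$ exits and at most $2t$ entrances for this, so we can make the bridges pairwise disjoint.

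Every bridge leads from earlier hubs to later ones, so the resulting graph $G$ is acyclic. For each $s$, the bridges of order $s$ have $O(N)$ vertices in total. Hence, property 1 holds.

To verify property 2, fix $S$, let $d\ge1$ be the depth of $G-S$, and define $h:V(G)\setminus S\to\{1,\dots,d\}$ as in Lemma~\ref{lemma:sc}. Let $r_u$ be the number of vertices of $S$ in hub $u$, and put
$$\lambda_u=\left\lceil\frac{2t}{(3r_u+1)^2}\right\rceil.$$

First, we assign to each hub $u$ a value $g(u)\in\{1,\dots,d\}$ that is a multiple of $\lambda_u$. Call an entrance $x$ of the hub \emph{faulty} if $x\in S$ or $h(x)>g(u)$. Call an exit $x$ \emph{faulty} if $x\in S$ or $h(x)<g(u)$. We claim that $g(u)$ can be chosen so that hub $u$ has at most $6r_u$ faulty entrances and exits altogether.

Write $r=r_u$. If $3r+1>2t$, then $\lambda_u=1$ and there are only $4t\le6r$ entrances and exits, so we can take $g(u)=1$. Otherwise, select $2r+1$ lanes avoiding $S$ from among the first $3r+1$. Each of them has length at least $\lambda_u$. Let $\theta$ be the median of the values of $h$ at their first vertices. Then $r+1$ of the selected lanes start at a vertex with $h\le\theta$, and $r+1$ of them end at a vertex with $h\ge\theta+\lambda_u$. In particular, $1\le\theta<\theta+\lambda_u\le d$.

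Let $g(u)$ be a multiple of $\lambda_u$ in $[\theta,\theta+\lambda_u]$. By Lemma~\ref{lemma:sc}, applied to the first superconcentrator of the hub, at most $r$ entrances outside $S$ are faulty. Applying it to the second one, we see that at most $r$ exits outside $S$ are faulty. At most $r$ further entrances and exits belong to $S$, which proves the claim.

Next, we show that the bad pairs of $g$ have small total weight. Consider a bridge $H$ of order $s$, from $I_i$ to $I_j$. Suppose that it contains $r_H$ vertices of $S$, and that $z_H$ of its inputs and outputs are faulty. Discard the $z_H$ hubs of $I_i\cup I_j$ that meet $H$ in a faulty vertex. Of the remaining hubs, discard $r_H$ from $I_i$ with the largest values of $g$, and $r_H$ from $I_j$ with the smallest values (or all of them, if there are fewer).

Suppose that a bad pair $u\in I_i$, $v\in I_j$ survives. Then $H$ has $r_H+1$ non-faulty inputs $x$ with $h(x)\ge g(u)$, and $r_H+1$ non-faulty outputs $y$ with $h(y)\le g(v)\le g(u)$. This contradicts Lemma~\ref{lemma:sc}. Therefore, $I_i\times I_j$ contains at most $(2r_H+z_H)s$ bad pairs.

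For any pair $u<v$, there is a power of two $s$ with $s\le v-u<2s$. The intervals of size $s$ containing $u$ and $v$ are joined by a bridge, and $1/(v-u)\le1/s$. Since the bridges are pairwise disjoint, and so are the hubs, it follows that
\begin{equation}\label{eq:upper}
\sum_{u<v\ \mathrm{bad}}\frac1{v-u}\le\sum_H(2r_H+z_H)\le2|S|+6\sum_ur_u\le8|S|.
\end{equation}

Finally, we estimate the sizes of the level sets of $g$. As $(3r+1)^2\le16^r$ for every integer $r\ge0$, the function $g$ takes at most $16^rd/(2t)$ different values on the hubs with $r_u=r$. The sum of $1/c(u)$ over a level set is $1$. Hence,
$$\sum_{u=1}^N\frac{32^{-r_u}}{c(u)}\le\sum_{r\ge0}32^{-r}\,\frac{16^rd}{2t}=\frac dt.$$
By the inequality between the arithmetic and geometric means, and because $\ln32<4$, we get
\begin{equation}\label{eq:lower}
\sum_{u=1}^N\ln c(u)\ge N\ln\frac{tN}{d}-4|S|.
\end{equation}
Lemma~\ref{lemma:bad}, together with (\ref{eq:upper}) and (\ref{eq:lower}), yields $N\ln(tN/d)\le36|S|$. This is property 2.\hfill$\Box$

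\section{Dense long paths and expensive pebblings}

Now we deduce Theorems~\ref{thm:egs} and~\ref{thm:pebble}. Throughout, $C$ is the constant in Theorem~\ref{thm:depth}.

\bigskip

\textit{Proof of Theorem \ref{thm:egs}.} Put $y=mL/n$ and $Q=n+mL/\log(2+y)$.

For the lower bound, take a graph with $M$ edges that has property $P(m,n)$. Clearly, $M\ge n$. We also have $M>m$, since otherwise we could delete the tails of all edges. Let $q=\lceil\log(M+1)\rceil$ and $r=q-\lfloor\log n\rfloor$. Then
$$1\le r\le q,\qquad q\ge L/2,\qquad r\le\log(8M/n).$$
By Theorem~\ref{thm:depth}(i), deleting the tails of at most $rM/q$ edges reduces the depth to at most $n$, and so destroys all paths of length $n$. Thus $m<rM/q$. With $x=M/n$, this gives $y<2x\log(8x)$. If $x<y$, then $\log(8x)\le4\log(2+y)$. So, whether or not $x<y$, we have $x\ge y/(8\log(2+y))$. Combining this with $M\ge n$, we obtain $M\ge Q/9$.

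For the upper bound, let $K$ be a sufficiently large constant, and take the graph in Theorem~\ref{thm:depth}(ii) with $\nu=\lceil KQ\rceil$ vertices. It has at most $2\nu$ edges. Since $2+y\le(m+n)^3$, we have $Q\ge m/3$, and hence $m\le\nu/C$. Furthermore, $\nu\le2K(m+n)^2$, which gives $\log\nu\le(\log K+3)L$. Using $\nu\ge KmL/\log(2+y)$, we get
$$\nu^{Cm/\nu}\le(2+y)^{C(\log K+3)/K}\le(2+y)^{1/4}.$$
On the other hand,
$$\nu\ge Kn\left(1+\frac{y}{\log(2+y)}\right)\ge\frac{Kn}{4}(2+y)^{1/4}.$$
After the deletion of any $m$ vertices, the depth is therefore at least $Kn/(4C)\ge n+1$. So the graph has property $P(m,n)$.\hfill$\Box$

\bigskip

In the last proof, the division into two cases is modeled on~\cite{BHK19}, and the averaging over residue classes is taken from~\cite{ABP17}.

\bigskip

\textit{Proof of Theorem \ref{thm:pebble}.} It suffices to construct such a graph with $O(n)$ vertices, as we can then rescale $n$ and add isolated vertices. Let $G$ be the $n$-vertex graph in Theorem~\ref{thm:depth}(ii), and set
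$$w=\left\lfloor\frac{n\log\log n}{4C\log n}\right\rfloor.$$
If $n$ is large, then after the deletion of at most $2w$ vertices, the depth of $G$ is at least $n/(C\sqrt{\log n})\ge w$.

Attach to $G$ a superconcentrator of order $n$ whose inputs are the vertices of $G$, and fix $w$ of its outputs, $o_0,\dots,o_{w-1}$. Add a new path $z_1z_2\dots z_n$, and for every $i$, an edge from $o_{i\bmod w}$ to $z_i$. The resulting graph has $O(n)$ vertices and maximum in-degree $2$.

Consider any pebbling. The sink $z_n$ gets pebbled, hence so does every $z_i$. Let $T_i$ be the first time at which $z_i$ is pebbled, so that $T_1<\dots<T_n$. We claim that whenever $1\le a\le n-2w$,
\begin{equation}\label{eq:phase}
\sum_{T_a\le i<T_{a+2w}}|P_i|\ge w^2.
\end{equation}
Summing (\ref{eq:phase}) over $\lfloor(n-1)/(2w)\rfloor$ disjoint periods shows that the cost is $\Omega(wn)$, as required.

Suppose that (\ref{eq:phase}) fails. The period $[T_a,T_{a+w})$ contains at least $w$ times, so it contains a time $\tau$ with $|P_\tau|<w$. Let $U$ be the set of vertices of $G$ from which some $o_j$ can be reached along a path avoiding $P_\tau$. Any $w$ vertices of $G$ are linked to $o_0,\dots,o_{w-1}$ by $w$ disjoint paths, one of which avoids $P_\tau$. Hence, $|V(G)\setminus U|<w$.

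The vertices $z_{a+w},\dots,z_{a+2w-1}$ are first pebbled in the period $(\tau,T_{a+2w})$. Therefore, every $o_j$ carries a pebble at some time in $[\tau,T_{a+2w})$. If a vertex outside $P_\tau$ carries a pebble in this period, then so do all of its in-neighbors. Going backwards along the paths in the definition of $U$, we see that every vertex of $U$ carries a pebble at some time in $(\tau,T_{a+2w})$.

As (\ref{eq:phase}) fails, there is a residue class modulo $w$ such that the sets $P_i$, with $i$ in this class and $T_a\le i<T_{a+2w}$, have fewer than $w$ elements in total. Let $R$ be their union. By the choice of $w$, the graph $G$ has a path $v_1\dots v_w$ inside $U\setminus R$.

Pick a time $\sigma\in(\tau,T_{a+2w})$ with $v_w\in P_\sigma$. If $i\ge2$ and $v_i$ carries a pebble, then one step earlier $v_i$ or $v_{i-1}$ carried one. The path avoids $P_\tau$, so by induction on $j=0,\dots,w-1$, we have $\sigma-j>\tau$, and $P_{\sigma-j}$ contains some $v_i$ with $i\ge w-j$. One of these $w$ consecutive times lies in the chosen residue class. Thus the path meets $R$, a contradiction.\hfill$\Box$

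\end{document}
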